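# The size of triangulations filling a given 3-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a triangulation of $S^3$ with $n$ tetrahedra and bounded degree extends to a triangulation of the 4-ball with $O(n)$ simplices and bounded degree. The ball is the trace of $O(n)$ local moves that simplify the triangulation. These moves are found with the Ricci flow on orbifolds.

## 1 Introduction

The *degree* of a triangulation is the largest number of simplices at a vertex. Our main result is a linear isoperimetric inequality for triangulated 3-spheres.

**Theorem 1.** *For each $d$ there is a constant $C$ with the following property. Let $\mathcal T$ be a triangulation of $S^3$ with $n$ tetrahedra and degree at most $d$. Then $\mathcal T$ is the boundary of a triangulation of the standard PL 4-ball with at most $Cn$ simplices and degree at most $C$.*

The order of growth is optimal, and nothing is assumed about the knots in the 1-skeleton of $\mathcal T$. Theorem 1 allows one to remove vertices of high degree from 4-manifolds.

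**Corollary 1.** *There is a constant $C$ such that any closed PL 4-manifold triangulated with $n$ simplices has a triangulation with at most $Cn$ simplices and degree at most $C$.*

By [18, Appendix A], it follows that the least size of a triangulation of a closed smooth 4-manifold is comparable to the least volume of a metric of bounded geometry on it.

King [13] used almost normal surfaces to sweep out any triangulated $S^3$ with $2^{O(n^2)}$ critical points. This led him [14] and Mijatović [20] to simplify any such triangulation by $2^{O(n^2)}$ local moves. Links in the 1-skeleton can have exponential bridge number [14], so sweepouts cannot be made short.

Gromov [10] conjectured that null-cobordant manifolds of bounded geometry have fillings of linear size. Costantino and Thurston [8] proved a quadratic bound in dimension three. The bound $O(n^{1+\varepsilon})$ is known in all dimensions, see [7] and [18], and see [17] for recent work. These results do not control the topology of the filling.

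We deduce Theorem 1 from a statement about local moves. Let $\mathcal F$ be the class of closed 3-manifolds whose components are $S^3$ or connected sums of copies of $S^1\times S^2$. An *$s$-move* replaces a triangulated 3-submanifold $A$ by another one, $A'$, with the same boundary. Both have at most $s$ tetrahedra, and the move is of one of four kinds.

1. *Retriangulation:* $A'$ is homeomorphic to $A$ relative to the boundary.
2. *Trivial surgery:* $A$ and $A'$ are solid tori, and the meridian of $A'$ is a longitude of $A$ that bounds a disc outside $A$.
3. *Sphere surgery:* $A=S^2\times I$, and $A'$ consists of two balls.
4. *Deletion:* $A=S^3$ and $A'=\emptyset$.

A trivial surgery adds a summand $S^1\times S^2$, so all moves preserve $\mathcal F$. As in [20], intermediate triangulations may be arbitrary gluings of tetrahedra. A retriangulation is then a bounded sequence of Pachner moves [6].

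**Theorem 2.** *There is a constant $s$ such that any triangulation with $n$ tetrahedra of a manifold in $\mathcal F$ can be reduced to the empty complex by at most $sn$ $s$-moves. If its degree is at most $d$, then all intermediate degrees can be kept below $s$, with $s$ depending on $d$.*

We do not prove that linearly many Pachner moves alone suffice. Our constants come from compactness arguments and are not explicit.

Here is an outline of the proof. At each stage the manifold is the union of a graph manifold and the exterior of a link $L$ in a closed manifold $Y$. We regard $(Y,L)$ as a Riemannian orbifold of bounded geometry. It has a potential $\Psi\ge0$, which is initially $O(n)$. Each change of the orbifold costs a number of moves proportional to the drop of $\Psi$. Where the metric is not almost hyperbolic, we run the Ricci flow with surgery for a fixed time and leave the rest untouched. If it is almost hyperbolic everywhere, the topology forces either a simplification of the graph manifold or a short Dehn filling.

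There are two difficulties. First, the boundary of a hyperbolic region is as large as its interior, so the errors from localising the flow could cancel the gain. We cut the flow off with a Green's function. Second, the flow destroys bounded geometry. We restore it by cutting out the thin part and attaching conformally flat caps, which lowers $\Psi$.

Using a scalar curvature integral as a potential is in the spirit of Anderson's programme [1]. We also use Gromov's $\mu$-bubbles [11], Escobar's conformally invariant form [9] and Neumann's plumbing calculus [22].

Section 2 collects facts on the Ricci flow. Section 3 translates changes of orbifolds into moves, and Section 4 defines $\Psi$. Sections 5 and 6 treat the two difficulties. Theorem 2 is proved in Section 7 and Theorem 1 in Section 8. The argument for graph manifolds is postponed to Section 9.

We choose constants in the order
$$k,\ \theta,\ w,\ \Lambda,\ \Lambda^+,\ \epsilon,\ \eta,\ r_1,\ r_2 .$$
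Here $\theta,w,\epsilon,\eta$ are small and the others are large, each in terms of its predecessors; $\Lambda$ also depends on $d$. The word *bounded*, the symbol $O(\cdot)$ and the positive constants $c,C$ depend on nothing else. We say so when independence of a constant matters. We write $|U|$ for the number of unit balls needed to cover $U$, and $B(X,r)$ for the $r$-neighbourhood of $X$.

## 2 A survey of Ricci flow on orbifolds

An *orbifold* $\mathcal O=(Y,L)$ is a closed orientable 3-orbifold, possibly disconnected, whose singular set is a link $L\subset Y$ of order $k\ge7$. An embedded sphere meeting $L$ once is a *teardrop*, and one meeting $L$ twice is a *football*. Teardrops are the only possible bad 2-suborbifolds.

**Definition 1.** A metric is *$\Lambda'$-bounded* if $|\nabla^j\mathrm{Rm}|\le\Lambda'$ for $j\le2$, and $\operatorname{vol}B(x,r)\ge r^3/\Lambda'$ for all $x$ and all $r\le1/\Lambda'$. It is *$\Lambda'$-regular* if the curvature bounds hold for $j\le10$.

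Let $\rho(x)$ be the largest $r\le1$ such that the sectional curvature is at least $-r^{-2}$ on $B(x,r)$. This function is 1-Lipschitz. The point $x$ is *$v$-thick* if $\operatorname{vol}B(x,\rho(x))\ge v\rho(x)^3$.

Let $R$ be the scalar curvature, $h=\mathrm{Ric}+2g$ and $u=\operatorname{tr}h=R+6$. We use the normalised flow $\partial_tg=-2h$ up to the time $T=\frac14\log5$, which corresponds to time 1 for the usual flow. Along it,
$$\partial_th=\Delta h+\mathrm{Rm}*h-4h.\tag{1}$$

**Theorem 3** (Perelman [23], Kleiner–Lott [15]). *A $\Lambda'$-bounded orbifold without teardrops has a Ricci flow with surgery on $[0,T]$, whose time slices have no teardrops. If the surgeries are sufficiently fine, the following hold.*

1. *The flow is noncollapsed in terms of $\Lambda'$. There is $K_0=K_0(\Lambda')$ such that each point with $|\mathrm{Rm}|\ge K_0$ has a canonical neighbourhood: a neck, a cap or a positively curved component. At such points $|\mathrm{Rm}|\le CR$, $|\nabla R|\le CR^{3/2}$ and $|\partial_tR|\le CR^2$.*
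2. *A surgery cuts necks of a small radius $a$, caps them, and discards regions covered by canonical neighbourhoods. Each cap has volume $O(a^3)$ and $R\ge ca^{-2}$, and the volume drops by at least $a^3$ per cap.*
3. *At time $T$ we have $R\ge-8$. If $R\ge2$ initially, the flow is extinct by time $T$.*
4. *For a given $v>0$ there is $r>0$, independent of $\Lambda'$, with the following property. If $x$ is $v$-thick at time $T$, then $\rho(x)\ge r$, and on $B(x,r)\times[T-r^2,T]$ the flow is smooth with $|\mathrm{Rm}|\le r^{-2}$.*

See [15, Sections 7 and 8]. Property (4) combines [15, Proposition 8.1] with bounded curvature at bounded distance and Hamilton–Ivey pinching; compare [23, 6.3 and 6.8] and [2, Section 3]. We treat $T$ as a surgery time, using the necks of [12, Proposition 3.2]. The final slice $\mathcal O_T$ then has bounded geometry in terms of $\Lambda'$. We also discard any component once it is covered by canonical neighbourhoods.

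Put
$$\Phi(g)=\int f(u),\qquad f(u)=\tfrac12(1+e^{-u/2}).$$
Let $\partial_tg=-2\psi h$ for a function $\psi$. The variation formula for $R$ and the identity $\operatorname{div}h=\frac12\nabla u$ give
$$\frac{d\Phi}{dt}=-\int\psi\,\mathfrak d+\frac14\int e^{-u/2}(h-ug)(\nabla u,\nabla\psi),\tag{2}$$
where
$$\mathfrak d=e^{-u/2}\left(\tfrac18|\nabla u|^2+\tfrac12|h|^2\right)+\tfrac12u(1-e^{-u/2})\ \ge\ c\min(1,|h|^2).$$
Since $f>\frac12$ and $f\to\frac12$ as $u\to\infty$, surgeries decrease $\Phi$.

We shall glue metrics along isometric boundaries. Let $H_1,H_2$ be their mean curvatures, positive for convex boundaries. Miao's smoothing [19] in a layer of width $\sigma$ is $C^0$-close to the glued metric. Its scalar curvature is a bounded function plus $2(H_1+H_2)$ times an approximate delta function. If $H_1+H_2>0$, one can also smooth so that lower bounds for $R$ drop arbitrarily little [4, Theorem 5]. Both constructions are given by local formulas, so they are uniform under bounded geometry.

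## 3 Decompositions and operations

Triangulate $I\times S^1$ by dividing it into three squares and coning each from its centre. A *prism* is a solid torus $\Delta^2\times S^1$ whose three sides are triangulated in this way. The three edges $I\times\{*\}$ form a section over $\partial\Delta^2$, which defines an Euler number. We fix one prism for each of the Euler numbers $0,\pm1$.

A *fibred piece* is a circle bundle over a compact connected triangulated surface, with one prism over each triangle. Its Euler number is the sum of those of its prisms.

**Definition 2.** A *decomposition* of a triangulated $M\in\mathcal F$ over $(Y,L)$ presents $M$ as a union, along tori, of fibred pieces and the exterior $N$ of $L$. Each torus of $\partial N$ is glued to a fibred piece, meridians to fibres. Each other torus lies over a circle with three edges, and its gluing exchanges fibre and section. The *weight* of the decomposition is
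$$J=\#\text{prisms}+a_0\,\#\text{tori}+\tfrac1{10}\sum_v(\deg v-60)_+ ,$$
where $v$ runs over the vertices of the bases, $\deg v$ counts edges, and $a_0$ is a large absolute constant.

Whenever a vertex of a base has $\deg v\ge100$, we split off an interior vertex of degree 50. This is a retriangulation of $M$. It adds two prisms and lowers $J$ by at least 1. So the degrees in the fibred pieces stay bounded.

We triangulate pairs $(Y,L)$ so that $L$ has a neighbourhood made of copies of $D^2\times I$, each bounded laterally by the annulus above. An *operation* is one of the following changes, carried out on a bounded number of tetrahedra.

- (O1) Retriangulate the pair.
- (O2) Do integral surgery on a knot in $Y\setminus L$, and add the new core to $L$.
- (O3) Cut along a football, or a sphere disjoint from $L$, and cone off both copies.
- (O4) Delete a component that is a spherical orbifold.

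**Proposition 1.** *Each operation can be realised by boundedly many moves on $M$, raising $J$ by a bounded amount.*

*Proof.* In (O1), the old and new exteriors are related by a bounded homeomorphism that preserves meridians. We interpolate between their boundaries by prisms. In (O2), the solid torus removed from $N$ becomes a fibred piece over a disc. In (O3), a sphere disjoint from $L$ requires a sphere surgery. A football meets $N$ in an annulus, whose neighbourhood becomes a band of prisms.

In (O4), a component without singular set lies in $\mathcal F$, so it is $S^3$ and we delete it. Otherwise its group in $SO(4)$ contains a rotation of order $k\ge7$. Both images of the group in $SO(3)$ are then cyclic or dihedral. So the group preserves a Hopf link containing all the axes, and the exterior is a free quotient of $T^2\times I$ or of a solid torus. This is a bounded Seifert manifold, which we present as a union of fibred pieces [22]. ∎

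To *erase* a component of $L$ means to remove it from $L$ without changing $Y$. The next claim is proved in Section 9.

**Proposition 2.** *In each of the following cases one can lower $J$ by some $j\ge1$, using $O(j)$ moves and keeping the degree bounded.*

*(a) There is a teardrop. Then the component of $L$ that it meets is erased, together with all components adjacent to the same fibred piece.*

*(b) $M\ne\emptyset$, and some slopes on $\partial N$, including the meridians, are declared exceptional. The other exceptional slopes have bounded length and lie on tori of bounded size. Filling any set of tori of $\partial N$ along non-exceptional slopes gives a manifold whose interior has a complete negatively curved metric with hyperbolic cusps. Then either $(Y,L)$ is unchanged, or some components are erased, or one component is removed from $L$ and its torus is filled along a non-meridional exceptional slope.*

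We pass from metrics to triangulations with the uniform version of Whitehead's theorems, compare [18, Appendix A].

**Lemma 1.** *Each $\Lambda^+$-bounded orbifold has a smooth triangulation of bounded degree and distortion, called a model, with the following property. Suppose that $\mathcal O'$ is $\Lambda^+$-bounded and arises from $\mathcal O$ in boundedly many stages inside a set $U$. Suppose that each stage is a bounded change of metric, or a family of disjoint changes of types (O2)–(O4) with bounded geometry. Then $O(|U|)$ operations turn any model of $\mathcal O$ into a model of $\mathcal O'$.*

*Proof.* Choose a fine maximal separated net. Colour it with boundedly many colours so that nearby points have different colours. Start with standard neighbourhoods of $L$, and fit together triangulations of the charts around the net points, one colour at a time, as in [21, §10]. Each step takes place in disjoint balls, and its data range over a compact family. So finitely many choices suffice. The outcome near a point depends only on the coloured net and the metric within bounded distance. These outcomes are the models.

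For $\mathcal O'$ and the intermediate stages, keep all choices away from $U$. The same procedure, applied to the uniqueness theorem of [21, §10], gives common subdivisions of bounded complexity near $U$. They can be taken to contain the curves and spheres in question. A bounded subdivision is reached by one retriangulation for each edge, triangle and tetrahedron. ∎

**Lemma 2.** *Suppose the flow of Theorem 3 takes place in a region $U$, and the metric has only bounded changes near $\partial U$ and none outside. Then it is realised by $O(|U|)$ operations.*

*Proof.* Since $R$ is bounded below, the volume of the region remains $O(|U|)$. In each time slice, the points with $R\gg K_0$ lie in tubes and capped tubes. Shorten these to bounded length. This gives a diffeomorphic orbifold of bounded geometry.

Divide $[0,T]$ into boundedly many intervals, so short that during each one the complement of the tubes survives with bounded distortion. During such an interval a tube either persists or is replaced by two capped tubes, and a capped tube may lose a spherical summand. Changing the length of a tube takes one operation (O1) per neck. The other changes are of types (O3) and (O4), and so is the removal of a discarded component. ∎

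## 4 States and their potential

Let $q=\sum_{j\le20}|\nabla^jh|^2$, and define
$$E=\min_Z\Big(\eta^2\,\#Z+\int_{\mathcal O\setminus B(Z,1)}q\Big),\qquad\Psi=\Phi+\epsilon E,$$
where $Z$ runs over the finite subsets of $\mathcal O$. Changing the orbifold in a set $U$, within the $\Lambda^+$-bounded ones, raises $E$ by at most $C(\Lambda^+)\eta^2|U|$.

**Lemma 3.** *Let $K$ be a component of $L$ with an embedded tube of radius $2\iota$, on which $|\nabla^j\mathrm{Rm}|\le\Lambda'$ for $j\le10$. Let $\iota$ be small in terms of $\Lambda'$. Then one can erase $K$, changing the metric only in this tube, so that $\Phi$ drops by $c\cdot\operatorname{length}(K)$. The constant $c$ and the bounds for the new metric depend only on $\Lambda'$, $\iota$ and $k$. If $R\ge3$ before, then $R\ge2$ afterwards.*

*Proof.* Rescale by $1/\iota$. The tube of radius 1 is then close to a Euclidean tube with cone angle $2\pi/k$. Its boundary has mean curvature 1, and its cross-section has area $\pi/k$.

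Replace the cross-section by a spherical cap with boundary length $2\pi/k$ and geodesic curvature 2. Its area is at most $2\pi/k^2$. Perturb the new solid torus slightly to match the boundary metric, and smooth the corner, at which $H_1+H_2\approx1$. We have $f>\frac12$ on the old tube. On the new one $R$ is large, so $f<1$. As $k\ge7$, the claim follows. ∎

Fix $\iota$ for $\Lambda'=\Lambda$, so small that the tubes are disjoint and embedded in any $\Lambda$-regular orbifold.

**Definition 3.** A *state* is a $\Lambda^+$-bounded orbifold in which the tubes of radius $2\iota$ around $L$ are disjoint and embedded, and satisfy $|\nabla^j\mathrm{Rm}|\le\Lambda$ for $j\le10$.

Thus $\Lambda$-regular orbifolds are states. Erasing components turns a state into a state and, for small $\eta$, lowers $\Psi$ in proportion to their length.

**Construction 1.** For a state, choose $Z$ minimising $E$. Add a maximal 1-separated set of points $x\notin B(Z,2)$ with $\operatorname{vol}B(x,1)<w/2$. Call the resulting finite set $X$.

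By minimality, the integral of $q$ over any unit ball outside $B(Z,1)$ is at most $\eta^2$. Hence outside $B(Z,2)$ we have $|\nabla^jh|\le C(\Lambda^+)\eta$ for $j\le18$. Outside $B(X,2)$, unit balls also have volume at least $w/2$.

**Lemma 4.** *If $X=\emptyset$, then the slopes on $\partial N$ can be classified as in Proposition 2(b). Filling along a non-meridional exceptional slope gives a state and lowers $\Psi$ by at least $c$.*

*Proof.* Let $r_0$ be a large absolute constant. For large $k$, Jørgensen's inequality shows that axes of order $k$ in a complete hyperbolic orbifold have disjoint embedded tubes of radius $r_0+1$. By compactness, for small $\eta$ the components of $L$ have disjoint tubes of radius $r_0$, with metric close to
$$dr^2+\sinh^2r\,d\vartheta^2+\cosh^2r\,dz^2 .$$
Call a slope exceptional if it is the meridian or has length at most 20 on the torus $r=r_0$. In the second case, unless it is the meridian, the torus has bounded size.

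Between $r_0-1$ and $r_0$ we can interpolate to a hyperbolic cusp, keeping the curvature negative. A non-exceptional slope has length more than $2\pi$ on this cusp. So the Gromov–Thurston construction [3] gives the required metrics.

An exceptional slope other than the meridian has length $\ell\le1.1$ on the torus $r=r_0-3$. Let $A$ be the area of this torus. Its mean curvature is about 2, and it encloses a potential $\Phi$ of about $A/2$. Replace the inside by an almost flat solid torus with that slope as meridian. It has mean curvature about $2\pi/\ell>5$ and volume about $A\ell/4\pi<A/10$. After smoothing, the metric is bounded and $\Phi$ has dropped by a definite amount, both in terms of $w$ and $k$. The increase of $E$ is negligible for small $\eta$. ∎

## 5 Almost hyperbolic regions

We first show that a state can be improved unless almost all of its deviation from being hyperbolic is accounted for by $X$.

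**Lemma 5.** *There is $C_1$, independent of $\eta$ and $r_2$, with the following property. If $X\ne\emptyset$ and the inequality*
$$\int_{B(X,2r_2)\setminus B(X,6)}q\ \le\ C_1\eta^2\,\#X\tag{3}$$
*fails, then $O(\#X)$ operations lead to a state in which $\Psi$ is lower by $c\,\#X$.*

*Proof.* Let $\lambda>0$ be a small absolute constant. Let $v=1$ on $B(X,2r_2+2)$ and $\Delta v=\lambda v$ elsewhere. Testing the equation against a cutoff gives $\int v=O(\#X)$.

By the Poisson formula, a positive harmonic function on $\mathbb H^3$ has logarithmic gradient at most 2. So by compactness, for small $\lambda$ and $\eta$, we have $|\nabla v|\le2.1v$ beyond a fixed distance from $B(X,2r_2+2)$. Within that distance $v\ge2a$ for a constant $a>0$. Let $F$ be smooth and concave, with $F(v)=v/a$ near 0 and $F=1$ on $[2a,\infty)$. Then $\psi_0=F(v)$ satisfies
$$|\nabla\psi_0|\le2.1\,\psi_0,\qquad\Delta\psi_0\le\lambda\psi_0,\qquad\int\psi_0=O(\#X).$$
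The derivatives of $\log\psi_0$ up to order 22 are bounded in $L^2$ on unit balls.

By the pigeonhole principle, there is $b$, bounded away from zero, with $\int_{\{b\le v\le2b\}}\psi_0\le\#X$. Let $\xi$ be a cutoff that vanishes on $B(X,3)\cup\{v\le b\}$ and equals 1 outside $B(X,4)\cup\{v\le2b\}$. Put $\psi=\xi^2\psi_0$. Its support has size $O(\#X)$.

Run Yang's local flow $\partial_tg=-2\psi h$ for unit time. For its existence and continuation see [26] and [25]; the zeroth order term and the orbifold charts do not affect these arguments. From here on, constants are independent of $\eta$ and $r_2$.

Equation (1) now has its right side multiplied by $\psi$, with additional terms $\nabla\psi*\nabla h+\nabla^2\psi*h$. Local energy estimates and Gronwall's inequality keep $\int q\le C\eta^2$ on unit balls meeting the support. So the metric changes by at most $C\eta$ and remains a state. The inequalities for $\psi_0$ persist with $2.2$ and $2\lambda$. All terms involving derivatives of $\xi$ contribute at most $C\eta^2\#X$ below.

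Let $z$ be the traceless part of $h$. Up to a factor $1+O(\eta)$,
$$\mathfrak d=\tfrac18|\nabla u|^2+\tfrac12|z|^2+\tfrac5{12}u^2 .$$
Up to cubic terms, the last integral in (2) is
$$\tfrac14\int z(\nabla u,\nabla\psi)+\tfrac1{12}\int u^2\Delta\psi .$$
The operator norm of $z$ is at most $\sqrt{2/3}\,|z|$. So where $\xi=1$, the first term contributes at most $0.45\,\psi|z||\nabla u|$, whereas $\frac18|\nabla u|^2+\frac12|z|^2\ge0.5\,|z||\nabla u|$. The second contributes at most $\lambda\psi u^2/6$. Therefore
$$\frac{d\Phi}{dt}\le-c\int\psi|h|^2+C\eta^2\#X .$$

Put $G=\int\psi(q+|\nabla^{21}h|^2)$. Integration by parts and interpolation give
$$\frac d{dt}\int_{\mathcal O\setminus B(Z,1)}q\le-cG+C\int\psi|h|^2+C\eta^2\#X .$$
For small $\epsilon$, it follows that $\Psi$ drops by at least $c\epsilon\int_0^1G\,dt-C\eta^2\#X$.

Finally, let $\zeta$ be a cutoff that equals 1 on the domain in (3) and is supported where $\psi=1$. Both $\int\zeta^2q$ and the absolute value of its time derivative are at most $CG$. So the left side of (3) is at most $C\int_0^1G\,dt$. The lemma follows if $C_1$ is large. ∎

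Now consider the flow $g_t$ of Theorem 3 for a state without teardrops. For a set $S$ that is untouched by surgery, put
$$\mathcal E(S)=\sum_B\sup_t\left(\|h_t\|^2_{H^{20}(B)}+\|g_t-g_0\|^2_{H^{22}(B)}\right),$$
where $B$ runs over the unit balls of a fixed net that meet $S$. Distances refer to $g_0$.

**Lemma 6.** *Outside $B(Z,r_1-10)$ the flow is smooth and $|h_t|\le C(\Lambda^+)\eta$. If (3) holds, then*
$$\mathcal E\big(B(X,r_2)\setminus B(X,r_1)\big)\le C\,\#X,$$
*with $C$ independent of $r_2$.*

*Proof.* By Theorem 3(1), there are $\tau$ and $K_1$, depending on $\Lambda^+$, such that a point with $|h|\le1$ at time $t$ survives until $t+\tau$ with $|\mathrm{Rm}|\le K_1$.

Suppose that $|h|\le1$ outside $B(Z,r)$ up to time $t$. Then up to time $t+\tau$, equation (1) is linear with bounded coefficients there. An exponential barrier gives $|h|\le C(\eta+e^{-r'})$ outside $B(Z,r+r')$, with $C=C(\Lambda^+)$. Take $r'=\log(1/\eta)$ and repeat $\lceil T/\tau\rceil$ times. This proves the first claim.

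For the second, apply the energy estimate for (1) with a weight that is 1 on the region in question. Cut the weight off just inside $B(X,r_1)$, and let it decay like $e^{-10(r-r_2)}$ at distance $r>r_2$. The inner cutoff costs $C\#X$. The initial energy up to distance $2r_2$ is bounded by (3). The volume at distance about $r$ is at most $Ce^{3r}\#X$, so the remaining initial energy is also at most $C\#X$. This bounds the terms with $h_t$.

Integrating (1) in time expresses $\Delta_{g_0}(g_t-g_0)$ through $h_t-h_0$, lower order terms, and $\int(\Delta_{g_t}-\Delta_{g_0})h_t\,dt$. The last term is controlled because $|g_t-g_0|\le Ct$ compensates for the two extra derivatives of $h_t$. Elliptic estimates finish the proof. ∎

## 6 Thin regions and their caps

In this section we work in the final slice $\mathcal O_T$. Neighbourhoods in the metric $\rho^{-2}g$ are denoted by $B^*$. Let $W$ be the closure of a set of points that are not $w$-thick. By the Bishop–Gromov inequality, $\operatorname{vol}B(x,\rho/2)\le Cw\rho^3$ for $x\in B^*(W,1)$. In Lemmas 7 and 8, constants depend only on $\theta$ and $k$.

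**Lemma 7.** *Let $W'\subset B^*(W,\frac12)$ be closed. There is a smooth domain $\Omega$ with $W'\subset\Omega\subset B^*(W',\theta)$ whose boundary $\Sigma$ satisfies*
$$|H|\le C/\rho,\qquad\operatorname{area}(\Sigma\cap B(x,\rho/4))\le Cw\rho^2,$$
*and, for all functions $\zeta$ on $\Sigma$,*
$$\int_\Sigma|\nabla\zeta|^2+K_\Sigma\zeta^2\ge-C\int_\Sigma\rho^{-2}\zeta^2.\tag{4}$$
*The geometry and the collar width of $\Sigma$ are bounded in terms of the geometry of $\mathcal O_T$ near $\Sigma$.*

*Proof.* Choose a smooth function $\mu$ with $|\mu|\le C/\rho$ and $|\nabla\mu|\le C/\rho^2$. We require $\mu\ge100/(\theta\rho)$ on $B^*(W',\theta/3)$ and $\mu\le-100/(\theta\rho)$ outside $B^*(W',2\theta/3)$. Minimise $\operatorname{area}(\partial\Omega)-\int_\Omega\mu$.

Let $B$ be a ball of radius $r=\theta\rho/10$ around $x$. The gradient of $\operatorname{dist}(x,\cdot)^2/2r$ has divergence at most $4/r$. So adding $B$ to $\Omega$, or removing it, raises the area by at most $4/r$ times the change of volume. This forces both inclusions.

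By submodularity of the perimeter, $\Omega$ lifts to a local minimiser in the orbifold charts. Hence $\Sigma$ is smooth with uniform estimates, is orthogonal to $L$, and has $H=\mu$. Comparing $\Omega$ with $\Omega\setminus B(x,r)$, for a suitable $r\in[\rho/4,\rho/2]$, gives the area bound. The second variation and $R\ge-8$ give (4). ∎

Near a point $x\in\Sigma$, we now measure intrinsic lengths in the unit $10^{-4}\rho(x)$.

**Lemma 8.** *Each component $S$ of $\Sigma$ is a sphere, a football or a torus. Either $S$ has diameter at most $C$, or it is a chain of more than ten pieces of diameter at most $C$. The chain is a cycle of annuli, or a row of annuli with a disc at each end. Cone points occur only in the discs, at most one in each. Pieces that are not adjacent have distance at least 1.*

*Proof.* We use Pogorelov's test functions. Fix $x\in S$ and $r\in\{10,100\}$. Let $\zeta$ be a smooth function of the distance from $x$ that decreases from 1 to 0 on $[r,2r]$. Let $B_t$ be the ball of radius $t$, and $l(t)$ the length of its boundary. Fiala's inequality [24] says
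$$l'(t)\le2\pi\chi(B_t)-\int_{B_t}K_\Sigma,$$
where $\chi$ is the orbifold Euler characteristic. Insert this in (4) and integrate by parts. The area bound yields
$$\int_r^{2r}\chi(B_t)\,(-\zeta^2)'(t)\,dt\ge-Cw .$$

As $k\ge7$, either $0\le\chi(B_t)\le2$ or $\chi(B_t)\le-\frac12$. So $\chi(B_t)\ge0$ for a definite fraction of the radii. For small $w$, most of these also have $l(t)$ tiny. For such a radius, $B_t$ is an annulus without cone points, a disc with at most one, or all of $S$.

Take such a ball with $r=100$ and centre $x_0$ as the first piece. Suppose that the chain built so far has an end curve $\gamma$, and possibly a second end curve $\gamma_0$. Take such a ball $B$ with $r=10$, centred on $\gamma$, whose boundary misses $\gamma_0$.

The curve $\gamma$ separates $B$. Its old side leads to $x_0\notin B$, so it contains a boundary circle of $B$. Hence its new side is an annulus, or a disc with at most one cone point. If the new side misses $\gamma_0$, we append it to the chain. Otherwise, for the same reason, $\gamma_0$ is a core of this annulus. We then close the chain by adding the part between $\gamma$ and $\gamma_0$ to the last piece.

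The process terminates, and we repeat it at the other end. A chain of at most ten pieces has diameter at most $C$. Teardrops do not occur in $\mathcal O_T$. ∎

**Construction 2.** To each component $S$ we assign a Euclidean orbifold $D$ with convex boundary conformal to $S$, called its *cap*.

If $S$ is a torus, scale its flat metric so that a shortest closed geodesic has length $2\pi/k$. Let $D$ be the solid torus of radius 1 with this meridian and a core of order $k$.

If $S$ is a sphere or football of diameter at most $C$, let $D$ be the unit ball or its quotient by $\mathbb Z_k$.

If $S$ is a row, remove a point from each end disc, taking the cone point if there is one. Uniformise the rest as a cylinder of circumference $2\pi$ or $2\pi/k$. Choose parallels meeting the first and the last curve of the chain, and replace the two ends beyond them by the conformally equivalent hemispheres. This surface bounds a convex body of radius 1, or its quotient by $\mathbb Z_k$. Slightly smoothed, this is $D$.

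Divide $D$ along its axis into slices of length comparable to 1; the implied constants may depend on $k$. We claim that the part $S_i$ of $S$ in each slice satisfies
$$\int_{S_i}\rho^{-2}\le C(\theta,k)\,w.\tag{5}$$
This is clear if $S$ has diameter at most $C$. In a chain, two non-adjacent pieces are separated by a function of Dirichlet energy at most $Cw$, equal to 0 on one and 1 on the other. Each piece contains an essential loop of the flat surface. Two such continua at flat distance at most 100 have capacity bounded below. So each slice meets at most three pieces, which proves (5).

The same argument shows that the curves of the chain are meridians of $D$. Moreover, conformal embeddings of a few consecutive pieces into the cylinder form a normal family up to translation. So, after a suitable normalisation in the case of the ball, $g|_S=\omega^4g_D|_S$, where $\log\omega$ and its derivatives are bounded in terms of the geometry of $S$.

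Let $V$ be a union of components of $\mathcal O_T$ cut along disjoint surfaces as in Lemma 7. Extend $\omega$ boundedly over the caps, attach them with the metrics $\omega^4g_D$, and apply Miao's smoothing. We attach them along a parallel surface just outside $V$, so that the metric on $V$ is unchanged. Call the result $(\hat V,\hat g)$.

Define
$$Q(\phi)=\int_{\hat V}8|\nabla\phi|^2+\hat R\phi^2,\qquad Q_D(\varphi)=\int_D8|\nabla\varphi|^2+2\int_{\partial D}H\varphi^2,$$
where $D$ now stands for the union of the caps.

**Lemma 9.** *The geometry of $\hat V$ is bounded in terms of the geometry of $\mathcal O_T$ near $V$, and*
$$Q(\phi)\ge\int_V\left(4|\nabla\phi|^2+R\phi^2\right)+\int_{\partial V}\rho^{-1}\phi^2+\tfrac14Q_D(\omega\phi).\tag{6}$$
*Cutting along $\Sigma$ and capping both sides takes $O(|\Sigma|)$ operations, together with erasures of newly created components.*

*Proof.* The form $\int(8|\nabla\phi|^2+R\phi^2)+2\int_\partial H\phi^2$ is conformally invariant [9]. So
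$$Q(\phi)=\int_V(8|\nabla\phi|^2+R\phi^2)+2\int_{\partial V}H\phi^2+Q_D(\omega\phi),$$
up to an error from the smoothing. For small $\sigma$, the error is an arbitrarily small multiple of the squared $H^1$-norm of $\phi$ on a collar of $\partial V$.

The $L^4$-norm on the boundary is conformally invariant as well. By (5) and the trace inequality in each slice,
$$\int_{\partial V}\rho^{-1}\phi^2\le\sum_i\Big(\int_{S_i}\rho^{-2}\Big)^{1/2}\|\phi\|^2_{L^4(S_i)}\le C(\theta,k)\sqrt w\;Q_D(\omega\phi).$$
Since $|H|\le C(\theta)/\rho$, inequality (6) follows for small $w$ and $\sigma$.

A sphere or football of bounded diameter needs one operation (O3). For a chain, apply (O2) to each of its curves, with the framing given by $S$. For a torus of bounded diameter, do the same with one meridian of its cap. The annuli become footballs, to which we apply (O3).

This deals with tori. In a football, the two end discs have become footballs, and we cut along them. In a sphere they have become teardrops. We erase the new component by Proposition 2(a), whose fibred piece meets no other component. Then we cut along the two resulting spheres. ∎

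Let $\Omega$ be the domain given by Lemma 7 for $W'=B^*(W,3\theta)$. We include in $\Omega$ all components of $\mathcal O_T$ that meet $W$ and have diameter at most $100\theta$ in $\rho^{-2}g$.

**Lemma 10.** *The orbifold $\hat\Omega$ can be removed by $O(|\Omega|)$ operations and applications of Proposition 2(a).*

*Proof.* A component of small diameter has bounded size. For small $\theta$, its orbifold fundamental group is virtually nilpotent, by the generalised Margulis lemma [5]. By the orbifold theorem [15] it is modelled on $S^3$, $S^2\times\mathbb R$, $\mathbb E^3$ or Nil. The last two are impossible: they admit no axes of order $k\ge7$, and a component without axes lies in $\mathcal F$. So (O3) and (O4) remove it.

In the other components, take a maximal $10\theta$-separated set $P\subset W$. Apply Lemma 7 to $B^*(P,\theta)$ to get a domain $\Omega'$ in the interior of $\Omega$. Cut along $\partial\Omega'$ as well, and let $V$ be the resulting union of pieces of $\Omega$. We show that $\hat V$ has a bounded metric of uniformly positive scalar curvature.

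The balls $B(p,20\theta\rho(p))$, for $p\in P$, cover $\Omega$ with universally bounded overlap. Each contains a ball of comparable radius inside $\Omega'$ and another outside $\Omega'$. Apply the $L^1$ Poincaré inequality on these balls to $\phi^21_{\Omega'}$ and to $\phi^21_{\Omega\setminus\Omega'}$. Summing gives
$$\int_V\rho^{-2}\phi^2\le C_0\theta\Big(\int_V|\nabla\phi|^2+\int_{\partial V}\rho^{-1}\phi^2\Big),$$
with $C_0$ absolute. With (6) and $R\ge-8$, we get for small $\theta$
$$Q(\phi)\ge\frac1{2C_0\theta}\int_V\rho^{-2}\phi^2+\tfrac14Q_D(\omega\phi).\tag{7}$$
So the equation $-8\Delta\phi+\hat R\phi=1$ has a positive solution. It is bounded below by the maximum principle. We bound it above by Agmon's method.

There is an absolute constant $\alpha$ such that $B^*(x,r)$ is covered by $Ce^{\alpha r}$ unit balls of $\rho^{-2}g$. Let $F$ be $-\alpha$ times the distance from $x$ in this metric. By (5), the Dirichlet energy of $F$ on each $S_i$ is at most $Cw$. Extend $F$ over the caps by a local averaging operator from $H^1(\partial D)$ to $H^{3/2}(D)\subset W^{1,3}(D)$. Then $\|\nabla F\|_{L^3}^2\le C(\theta,k)w$ on each slice. Now
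$$Q(e^F\phi)=\int e^{2F}\phi+8\int|\nabla F|^2(e^F\phi)^2 .$$
By (7), the last term is at most half of the left side. On $V$ this holds because $\theta$ is small. On the caps it follows from the Hölder and Sobolev inequalities, because $w$ is small. Hence $\|e^F\phi\|_{L^2}\le C\|e^F\|_{L^2}\le C$. As $x$ is arbitrary, $\phi$ is bounded.

The metric $\phi^4\hat g$ has scalar curvature $\phi^{-5}\ge c$. Rescale so that $R\ge3$. Erase components by Proposition 2(a) and Lemma 3 until no teardrop remains. Then $R\ge2$, so the flow becomes extinct, and Lemma 2 applies. ∎

## 7 Proof of Theorem 2

**Lemma 11.** *Let a state have no teardrop, let $X\ne\emptyset$, and assume (3). Then there is a state in which $\Psi$ is lower by at least $c\,\#X$. It is reached by applications of Proposition 2(a) and a number of operations bounded linearly by the drop of $\Psi$.*

*Proof.* Run the flow of Theorem 3. For $j\ge r_1$, let $S_j$ be the shell of points whose initial distance from $X$ lies in $[j,j+1]$. By Lemma 6 the shells survive. By the *inside* of $S_j$ we mean the complement of the set of points at initial distance more than $j$.

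*Cutting.* Let $W$ be the closure of the set of points of $\mathcal O_T$ inside $S_{r_1}$ that are not $w$-thick. Let $\Omega$ be as in Section 6, and let $V$ be the closure of its complement. All points of $V$ are $w/4$-thick, and nearby points are $cw$-thick. By Theorem 3(4) and Lemma 9, the geometry of $\hat V$ is bounded in terms of $w,\theta,k$ alone.

*A conformal factor.* Let $b\ge0$ be a small smooth function on $[0,\infty)$, supported in $[0,\frac12]$, with $b(0)>0$. Let $\beta$ be a primitive of $b$. Among functions $\phi\ge0$ on $\hat V$ that equal 1 from $S_{r_2}$ outwards, minimise
$$Q(\phi)+2\int\phi^6-2\int\beta(\phi).$$
Inside $S_{r_2}$, the minimiser satisfies
$$-8\Delta\phi+\hat R\phi+6\phi^5=b(\phi).\tag{8}$$
By the maximum principle, $\phi$ is bounded above and below in terms of $b$ and the geometry of $\hat V$.

Compare $\phi$ with the constant 1. Between $S_{r_1+10}$ and $S_{r_2}$, the difference of the integrands is at least $c(\phi-1)^2-Cu^2$. The remaining region has size $O(\#X)$. With Lemma 6 we obtain $\int(\phi-1)^2\le C\#X$ on these shells, with $C$ independent of $r_2$.

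So for any $\delta>0$, a large $r_2$ provides an index $j$ such that the union $S$ of the shells $S_{j-10},\dots,S_{j+10}$ lies in this range and satisfies
$$\mathcal E(S)+\int_S(\phi-1)^2\le\delta\,\#X.\tag{9}$$
By (8), the same bound, up to a constant, holds for the squared $H^{22}$-norm of $\phi-1$ near $S_j$.

*The new metric.* Cut $\phi$ off to 1 in $S_j$, and call the result $\phi_1$. Let $\psi$ pass from 1 to 0 in $S_{j+2}$. Define $g'=\phi_1^4\hat g$ inside $S_{j+2}$, and $g'=g_0+\psi(g_T-g_0)$ elsewhere. This metric is $\Lambda$-regular for a constant $\Lambda$ depending only on $w,\theta,k$. This is how $\Lambda$ is chosen.

*The change of $\Phi$.* First follow the family $g_0+\psi(g_t-g_0)$. The first variation of $\Phi$ vanishes where $h=0$, so the terms from the shells are quadratic and are bounded by (9). By (2), $\Phi$ drops by at least $\mathcal D-C\delta\#X$. Here $\mathcal D$ is the space-time integral of $\mathfrak d$ inside $S_{j+1}$.

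For the cutting and the conformal change, all integrals are taken inside $S_{j+1}$. Let $R'$ be the scalar curvature of $g'$, and $u'=R'+6$. Then $\int R'\phi_1^6=Q(\phi_1)$.

Inside $S_j$, equation (8) gives $u'=b(\phi)\phi^{-5}\ge0$. Hence $f(u')+R'/4\le-\frac12+\frac14u'$ there. On $S_j$ we have $f(u')+R'/4\le-\frac12+Cu'^2$. Therefore
$$\int f(u')\phi_1^6\le-\tfrac14Q(\phi_1)-\tfrac12\int\phi_1^6+\tfrac14\int b(\phi_1)\phi_1+C\delta\#X .$$
By (6), the first two terms on the right add up to at most $\int_V\big(f(u)-p(u,\phi_1)\big)$, where
$$p(u,\phi)=f(u)+\tfrac14(u-6)\phi^2+\tfrac12\phi^6 .$$

The minimum of $p$ over $\phi$ is $f(u)-(1-u/6)_+^{3/2}$. This function is strictly convex for $u\le2.5$, with a double zero at 0. For $u\ge2.5$ it is positive and bounded away from zero, since $f>\frac12$. As $u\ge-2$, it follows that $p\ge c\min(1,(\phi-1)^2)$.

For small $b$, the integral of $\frac14b(\phi_1)\phi_1$ over $V$ is thus at most $\frac12\int_Vp$. Each point of $\partial V$ is near a ball in $\Omega$ whose volume is bounded below in terms of $w,\theta,k$. So the same integral over the caps is at most $\frac14\operatorname{vol}\Omega$. Removing $\Omega$ saves at least $\frac12\operatorname{vol}\Omega$. Altogether,
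$$\Phi(g')\le\Phi(g_0)-\Gamma+C\delta\#X,\qquad\Gamma=\mathcal D+\tfrac12\int_Vp+\tfrac14\operatorname{vol}\Omega .$$

*The change of $E$.* Let $Z'$ be a net in a unit neighbourhood of the caps. Then $\#Z'\le C\operatorname{vol}\Omega$.

On the rest of the inside of $S_j$, Theorem 3(4) and the linear equation (1) bound the Sobolev norms of $h_T$ in terms of $\mathcal D$. Equation (8) is a linear equation for $\phi-1$ with right side $-u\phi$. It bounds the Sobolev norms of $\phi-1$ in terms of $\mathcal D$ and $\int_Vp$. So this region contributes at most $C_2\Gamma$ to $E$, where $C_2$ depends only on $w,\theta,k$.

The shells near $S_j$ contribute $C\delta\#X$. Further out nothing has changed, and the old set $Z$ is no longer needed. For $\epsilon\le1/(2C_2)$, with $C_2$ enlarged to account for $Z'$, we get
$$\Psi(g')\le\Psi(g_0)-\epsilon\eta^2\#Z-\tfrac18\operatorname{vol}\Omega+C\delta\#X .$$

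By Lemma 6, a point of $X$ at distance at least $r_1$ from $Z$ lies in $W$. A ball of definite volume around it lies in $\Omega$. Hence $\#X\le C(\#Z+\operatorname{vol}\Omega)$, with $C$ independent of $r_2$. For small $\delta$, the potential drops by $c\,\#X$.

By Lemmas 1, 2, 9 and 10, the whole change takes $O(\#X)$ operations and applications of Proposition 2(a). The latter may also erase components in $\hat V$. We treat these by Lemma 3, which lowers $\Psi$ in proportion to the additional operations. ∎

Now let $\mathcal T$ triangulate $M\in\mathcal F$, with $n$ tetrahedra and degree at most $d$. It has a smoothing with a $\Lambda$-regular metric of size $O(n)$, see [18, Appendix A]. As in Lemma 1, $O(n)$ retriangulations turn $\mathcal T$ into a model. We start with the state $(M,\emptyset)$, for which $\Psi=O(n)$ and $J=0$. While $M\ne\emptyset$, we apply the first of the following steps that is available.

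1. If there is a teardrop, apply Proposition 2(a) and Lemma 3.
2. If $X\ne\emptyset$, apply Lemma 5 or Lemma 11.
3. Apply Proposition 2(b), which is possible by Lemma 4. If the pair changes, adjust the metric by Lemma 3 or Lemma 4.

The number of operations is bounded linearly by the total drop of $\Psi$, so it is $O(n)$. By Proposition 1, they account for $O(n)$ moves and raise $J$ by $O(n)$ in total. All other moves are paid for by a drop of $J$. So the process ends after $O(n)$ moves, with $M=\emptyset$. The degree is bounded throughout.

Lemma 13 below reduces an arbitrary triangulation to one of universally bounded degree. This proves Theorem 2. ∎

## 8 Proof of Theorem 1

The trace of a move $A\to A'$ is a manifold with boundary $A\cup A'$. It is a pinched product for a retriangulation, and a ball for the other moves. We use the same terms in dimensions one and two.

**Lemma 12.** *Suppose a closed triangulated manifold of dimension at most three is reduced to the empty complex by $m$ bounded moves, with bounded degree throughout. Then the union of the traces has a triangulation of bounded degree with $O(m)$ simplices, extending the given one.*

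*Proof.* Give each trace a bounded triangulation. We must prevent a vertex from taking part in too many moves. Let $\nu$ bound the number of neighbours of a vertex, and count for each vertex the moves that have involved it.

When a count reaches $2\nu$, *renew* the vertex: replace its star by the cone over its link with a new apex. Renewals are done in the order in which they fall due, so no count exceeds $3\nu$. Each renewal lowers the sum of the counts by at least $\nu-1$. Hence there are $O(m)$ of them.

Two derived subdivisions relative to the boundary make the result simplicial. ∎

We apply this to the moves of Theorem 2. It remains to identify the trace. Read backwards, a deletion adds a 0-handle and a sphere surgery adds a 1-handle. A trivial surgery adds a 2-handle along a curve that meets some sphere exactly once.

Suppose inductively that the manifold built so far consists of 0- and 1-handles. Every diffeomorphism of its boundary components extends [16], so this non-separating sphere is the belt sphere of a 1-handle. The 2-handle cancels it. Thus the whole trace is a 1-handlebody with boundary $S^3$, which is the standard 4-ball. This proves Theorem 1. ∎

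Circles and 2-spheres of bounded degree can be reduced by linearly many moves with bounded degree. For 2-spheres this is shown in the proof of Lemma 14. So Lemma 12 gives the analogue of Theorem 1 in these dimensions.

**Proof of Corollary 1.** Consider the dual cell decomposition. Its cells are PL balls, and each is a face of boundedly many others. Triangulate them in order of increasing dimension, using Theorem 1 and its analogues. In each of the four stages the size grows by a bounded factor and the degree stays bounded. ∎

**Lemma 13.** *Any triangulation of a closed 3-manifold with $n$ tetrahedra can be changed into one of universally bounded degree by $O(n)$ retriangulations of universally bounded size.*

*Proof.* In a cone over a circle or 2-sphere, a move on the link of the apex is effected by a retriangulation that splits off its trace. So if the link has bounded degree, linearly many retriangulations turn the cone into the ball of Lemma 12.

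Pass to the barycentric subdivision, which takes $O(n)$ Pachner moves. All dual cells are now cones. First treat the 2-cells. A retriangulation of a 2-cell suspends to one of the two adjacent 3-cells. After this, the boundaries of the 3-cells have bounded degree and total size $O(n)$, and we treat the 3-cells. ∎

## 9 Proof of Proposition 2

Write $|P|$ for the number of prisms of a fibred piece $P$, and $e(P)$ for its Euler number.

**Lemma 14.** *Let the base of $P$ be a sphere, a disc or an annulus, with boundedly many boundary edges. Let $e(P)$ be bounded. Then $O(|P|)$ retriangulations reduce $P$ to bounded size, keeping the degree bounded.*

*Proof.* Call the Euler number of a prism the *charge* of its triangle. A local change of the base that preserves the total charge lifts to a retriangulation of $P$.

A *finger* is a disc made of a row of small triangulated annuli, each containing one charged triangle, with all charges of the same sign. Insert an empty finger into a triangle of the base. Moving it to an adjacent triangle is a bounded change, whatever its length. Move it along a tour of a dual spanning tree. At each charged triangle, transfer the charge to the finger by adding or removing the annulus at its foot. At the end the finger has length $|e(P)|$, and all other charges are zero.

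As long as the base has many vertices, Euler's formula gives an interior vertex of degree at most 6 away from the finger. Remove it and retriangulate the hole by a fan. By planarity this can be done without creating double edges. Split vertices of high degree as in Section 3. Each of these steps lowers $J$ by at least 1, so there are $O(|P|)$ of them. ∎

**Lemma 15.** *Suppose that a fibre in $\partial P$ bounds a disc outside $P$. Then $O(|P|)$ moves replace $P$ by one solid torus for each component of $\partial P$, with the fibre as meridian. This lowers $J$ by at least $|P|$.*

*Proof.* Let $F$ be the base, and insert a collar outside $\partial F$. Do surgery on the fibre over each vertex of $F$, framed by nearby fibres. These surgeries are trivial, since a vertical annulus joins each fibre to the given disc.

The annuli over the edges of $F$ have become spheres. Do surgery on them. The prisms of $P$ become closed components of bounded size, which we delete. The collars become the required solid tori.

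On a torus of $\partial N$, this erases the corresponding component of $L$. On a torus shared with another fibred piece, the meridian is a section of that piece. So the solid torus adds one triangle to its base, and the torus disappears. A torus with $P$ on both sides leaves a bounded 3-sphere, which we delete. ∎

A teardrop meets $N$ in a disc bounded by a fibre. So Lemma 15 proves part (a) of Proposition 2.

For part (b), let $P$ be a piece that is not adjacent to $N$, whose base is a sphere, a disc or an annulus, and with $|e(P)|\le1$.

If the base is a disc and $e(P)=0$, then the fibre of the neighbouring piece bounds a disc in $P$, and Lemma 15 applies. In the other cases we first shrink $P$ by Lemma 14, and then use the following steps of the plumbing calculus [22].

- If the base is a sphere, we remove the component.
- If it is a disc and $e(P)=\pm1$, the fibration of the neighbour extends over $P$.
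- If it is an annulus and $e(P)=0$, the fibrations on its two sides extend over $P$ and match.
- If it is an annulus and $e(P)=\pm1$, the fibres on its two sides meet once, and we replace $P$ by a single torus.

A piece over an annulus is not glued to itself, because $\mathcal F$ contains no torus bundle. Each of the last three steps removes a torus and adds a universally bounded number of prisms. So for large $a_0$, the weight drops by at least $|P|$.

Assume now that there is no such piece. A *branch* is a maximal row of pieces $P_1,\dots,P_r$, where $P_r$ lies over a disc and the others lie over annuli. It is a solid torus. On its boundary, its meridian has the slope
$$\frac ab=e_1-\cfrac1{e_2-\cfrac1{\ddots-\cfrac1{e_r}}},\qquad e_i=e(P_i).$$
Here $|a|$ and $|b|$ are the intersection numbers with the section and the fibre of $P_1$. We have $|e_i|\ge2$ for $i\ge2$. By induction, $|b|\ge r$ and $|b|\ge|e_i|-1$ for $i\ge2$.

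Suppose that a branch is attached to $N$ along an exceptional slope. This slope is not the meridian of $L$, because $b\ne0$. So the torus, $a$ and $b$ are bounded, and hence so are $r$ and all $e_i$. By Lemma 14 we shrink the branch to a bounded solid torus, and we add it to $N$. This is the last alternative of part (b).

It remains to exclude the case where no branch is of this kind. Call a piece a *node* if its base is not a sphere, a disc or an annulus. A branch attached to a node also has $|e_1|\ge2$. So $|a|\ge2$, and the branch contributes a singular fibre.

A node together with its branches is therefore a Seifert manifold. Either its boundary is incompressible, or it is closed and its base orbifold is not a sphere with at most two cone points. By hypothesis, a component of $N$ together with its branches is negatively curved, and its boundary is incompressible.

Thus each component of $M$ is of one of four kinds:

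- it contains an incompressible torus;
- it is a closed Seifert manifold as above;
- it is closed and negatively curved;
- it is a row of pieces, all with $|e_i|\ge2$, hence a lens space with nontrivial finite fundamental group.

None of these manifolds has a free fundamental group. This contradicts $\emptyset\ne M\in\mathcal F$ and proves Proposition 2. ∎

## References

1. M T Anderson, *Scalar curvature and geometrization conjectures for 3-manifolds*, in: Comparison geometry, MSRI Publ. 30 (1997).
2. R H Bamler, *Long-time behavior of 3-dimensional Ricci flow, A*, Geom. Topol. 22 (2018).
3. S A Bleiler, C D Hodgson, *Spherical space forms and Dehn filling*, Topology 35 (1996).
4. S Brendle, F C Marques, A Neves, *Deformations of the hemisphere that increase scalar curvature*, Invent. Math. 185 (2011).
5. E Breuillard, B Green, T Tao, *The structure of approximate groups*, Publ. Math. IHÉS 116 (2012).
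6. M R Casali, *An equivalence criterion for PL-manifolds*, Rend. Sem. Mat. Univ. Politec. Torino 53 (1995).
7. G R Chambers, D Dotterrer, F Manin, S Weinberger, *Quantitative null-cobordism*, J. Amer. Math. Soc. 31 (2018).
8. F Costantino, D Thurston, *3-manifolds efficiently bound 4-manifolds*, J. Topol. 1 (2008).
9. J F Escobar, *The Yamabe problem on manifolds with boundary*, J. Differential Geom. 35 (1992).
10. M Gromov, *Quantitative homotopy theory*, in: Prospects in mathematics, Amer. Math. Soc. (1999).
11. M Gromov, *Four lectures on scalar curvature*, arXiv:1908.10612.
12. H Huang, *Three-orbifolds with positive scalar curvature*, arXiv:1210.7331.
13. S A King, *The size of triangulations supporting a given link*, Geom. Topol. 5 (2001).
14. S A King, *How to make a triangulation of $S^3$ polytopal*, Trans. Amer. Math. Soc. 356 (2004).
15. B Kleiner, J Lott, *Geometrization of three-dimensional orbifolds via Ricci flow*, Astérisque 365 (2014).
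16. F Laudenbach, V Poénaru, *A note on 4-dimensional handlebodies*, Bull. Soc. Math. France 100 (1972).
17. G Lim, *Quantitative asphericalization and Gromov's linear bordism problem*, arXiv:2609.25116.
18. F Manin, S Weinberger, *Quantitative PL bordism*, arXiv:2311.16389.
19. P Miao, *Positive mass theorem on manifolds admitting corners along a hypersurface*, Adv. Theor. Math. Phys. 6 (2002).
20. A Mijatović, *Simplifying triangulations of $S^3$*, Pacific J. Math. 208 (2003).
21. J R Munkres, *Elementary differential topology*, Ann. of Math. Studies 54 (1966).
22. W D Neumann, *A calculus for plumbing applied to the topology of complex surface singularities and degenerating complex curves*, Trans. Amer. Math. Soc. 268 (1981).
23. G Perelman, *Ricci flow with surgery on three-manifolds*, arXiv:math/0303109.
24. K Shiohama, T Shioya, M Tanaka, *The geometry of total curvature on complete open surfaces*, Cambridge Univ. Press (2003).
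25. G Xu, *Short-time existence of the Ricci flow on noncompact Riemannian manifolds*, arXiv:0907.5604.
26. D Yang, *Convergence of Riemannian manifolds with integral bounds on curvature I*, Ann. Sci. École Norm. Sup. 25 (1992).
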